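\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,a4wide,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\IFW}{I_{\mathrm{FW}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Large deviations for the 3D Navier--Stokes equations]{Large Deviations for the Three-Dimensional Navier--Stokes Equations with Rough Gradient Noise}
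\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle (LDP), with matching upper and lower bounds, for weak solutions to the 3D Navier--Stokes equations with small gradient noise of vanishing correlation length. The initial datum is any field of finite energy, the time horizon is arbitrary, and the nonlinearity is not tamed. For sufficiently rough noise, the LDP holds for every family of Leray--Hopf martingale solutions, with one and the same rate function. If the noise is logarithmically smoother than the derivative of white noise, this rate function is exactly the Freidlin--Wentzell functional. For smoother noise, including white noise, the LDP holds for the solutions produced by Leray's regularization. Uniqueness for the skeleton equation is never used. It is replaced by a converse to Leray's existence theorem: every Leray--Hopf solution is a limit of solutions to linear Oseen equations with smooth, approximately consistent drifts.
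\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the small-noise asymptotics of the Navier--Stokes equations on $\T^3$ with Stratonovich gradient noise,
\begin{equation}\label{eq:SNS}
\dd Y^\eps=\big[\Delta Y^\eps-\Pi(Y^\eps\cdot\nabla Y^\eps)\big]\dd t+\sqrt\eps\sum_{\kappa_j\le n(\eps)}\Pi(\xi_j\cdot\nabla Y^\eps)\circ\mathrm{d}\beta_j,\qquad Y^\eps(0)=u_0 .
\end{equation}
Here $\Pi$ is the Helmholtz projection and $\xi_j=\kappa_j\vartheta(\kappa_j)e_j$, where $e_j$ is a divergence-free Fourier mode with wave number $\kappa_j$. The cut-off $n(\eps)$ tends to infinity as $\eps\downarrow0$. The function $\vartheta$ fixes the roughness of the noise: $\vartheta(r)=1/r$ gives white noise, and $\vartheta=1$ gives the spectrum of the Landau--Lifshitz noise.

In two dimensions, large deviations for the Navier--Stokes equations were studied in \cite{SS,CM} by the weak convergence method of \cite{BD}. Theewis and Veraar \cite{TV} settled the case of gradient noise on arbitrary domains, as an instance of an LDP in the critical variational setting of \cite{AV}. Their result was extended to non-coercive equations in \cite{Th} and to the primitive equations in \cite{AT}. For gradient noise of vanishing correlation length, Galeati and Luo \cite{GL} treated linear transport and the 2D Euler equations. All these works rely on uniqueness for the skeleton equation. This is why, for the 3D Navier--Stokes equations, they reach only tamed versions \cite{RZZ,TV}.

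For the true 3D equations uniqueness cannot be expected, see \cite{ABC,HWY,HQSZ}. The obstacle is the lower bound, which requires steering the random solution towards a \emph{prescribed} weak solution among possibly many. The closest earlier results are those of Quastel and Yau \cite{QY} for a lattice gas, and of Gess, Heydecker and Wu \cite{GHW} for additive Landau--Lifshitz noise. Both give an upper bound, but a lower bound only on a restricted class of paths. In \cite{GHW} this class is a closure of a weak-strong uniqueness class, and contains $L^4_{t,x}$. To our knowledge, an unrestricted LDP for weak solutions to the 3D equations has not been obtained before.

Our goal is to prove such an LDP for \eqref{eq:SNS}. Theorem \ref{th:main} includes the following statements.
\begin{itemize}[label=$-$]
\item For $\vartheta(r)=\log^{-s}(1+r)$ with $s>0$, \emph{every} family of Leray--Hopf martingale solutions satisfies the LDP with the Freidlin--Wentzell rate function.
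\item For $\vartheta(r)=r^{-s}$ with small $s\ge0$, every such family satisfies the LDP with a relaxed rate function. Its zeros are precisely the deterministic Leray--Hopf solutions.
\item For $\vartheta(r)=r^{-s}$ with $0\le s<2$, the solutions given by Leray's regularization satisfy the LDP with the relaxed rate function.
\end{itemize}
The last statement follows quickly from one observation: a feedback control can cancel the advecting velocity, and this makes the equation linear. The main work lies in the first two. There we approximate an arbitrary Leray--Hopf solution of the skeleton equation by linear flows, at no extra cost (Theorem \ref{th:approx}). Such a solution may dissipate anomalously and may violate the local energy inequality. The proof has three ingredients:
\begin{itemize}[label=$-$]
\item a single wave packet stores the energy of all unresolved scales, so that the Reynolds stress of the filtered solution becomes dissipative on average;
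\item adding an auxiliary flow and a divergence-free stress makes it dissipative at every point, up to a small error;
\item a pointwise dissipative stress is generated by two nested families of oscillating drifts.
\end{itemize}
Several tools are borrowed. Writing a drift through a skew-symmetric potential, and reading its oscillations as an eddy viscosity, is classical in homogenization \cite{FP}. The distinction between approximable and arbitrary weak solutions for rough drifts is due to Zhikov \cite{Zh}. Nonlocal effects of thin structures appear in \cite{CS}. Concentrated oscillations and temporal intermittency come from convex integration \cite{MS,CL}. The role of relaxed rate functions is discussed in \cite{FeG,GHW}.

Our method needs rough noise that acts by transport. It does not cover a fixed smooth noise or the additive noise of \cite{GHW}. For power-law spectra we do not know whether the relaxed rate function equals the Freidlin--Wentzell functional.

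\subsection*{Notation}
The torus $\T^3=\R^3/2\pi\mathbb Z^3$ carries the normalized measure. We write $H$ for the divergence-free $L^2$-fields with mean zero, and $V=H\cap H^1$ with $\|u\|_V=\|\nabla u\|_{L^2}$. The real trigonometric orthonormal basis of $H$ is $(e_j)$, with $-\Delta e_j=\kappa_j^2e_j$. The projection $P_n$ keeps the wave numbers up to $n$. We fix $T>0$ and $u_0\in H$, abbreviate $L^pX=L^p(0,T;X)$, and put $\X=L^2H$. Norms $L^p$ and $C^k$ of functions of $(t,x)$ refer to $[0,T]\times\T^3$.

For matrices, $(\nabla v)_{ij}=\partial_jv_i$, $(\dv R)_i=\sum_j\partial_jR_{ij}$, $(y\otimes m)_{ij}=y_im_j$ and $R:E=\sum_{ij} R_{ij}E_{ij}$. For a unit vector $\nu$, $\pi_\nu$ is the projection onto $\nu^\perp$. Finally, $s^-=\max(-s,0)$.

\section{Main result}

\subsection{The setting}
If $\Phi$ is a smooth skew-symmetric matrix field, then $\dv\Phi$ is divergence-free and
\begin{equation}\label{eq:skew}
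\dv(\nabla u\,\Phi)=(\dv\Phi\cdot\nabla)u=\dv(u\otimes\dv\Phi).
\end{equation}
For $b\in V^*$, the skew-symmetric field $\mathcal Kb=\Delta^{-1}(\nabla b-\nabla b^{\top})\in L^2$ has divergence $b$. Hence $B(b,u)\coloneqq\Pi\dv(\nabla u\,\mathcal Kb)$ extends $\Pi(b\cdot\nabla u)$, and
\begin{equation}\label{eq:B}
\|B(b,u)\|_{H^{-3}}\le C\min\{\|b\|_{V^*}\|u\|_V,\|b\|_H\|u\|_H\},\qquad \|B(b,u)\|_{V^*}\le\|b\|_{L^\infty}\|u\|_H .
\end{equation}

\begin{assumption}\label{ass}
The function $\vartheta\colon[1,\infty)\to(0,\infty)$ is non-increasing and $r^2\vartheta(r)\to\infty$ as $r\to\infty$. The cut-off $n=n(\eps)$ satisfies $n\to\infty$ and $\eps n^5\to0$ as $\eps\downarrow0$.
\end{assumption}

Let $U$ be the Hilbert space with orthonormal basis $(\xi_j)$. Then $V\hookrightarrow U\hookrightarrow V^*$. Splitting into low and high modes gives
\begin{equation}\label{eq:ehrling}
\sup_l\|g_l\|_{L^2V}<\infty\ \text{ and }\ \|g_l\|_\X\to0\quad\Longrightarrow\quad\|g_l\|_{L^2U}\to0 .
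\end{equation}

\begin{definition}
Let $\A$ be the set of weakly continuous $u\colon[0,T]\to H$ with $u\in L^2V$ and $u(0)=u_0$ such that
\begin{equation}\label{eq:EI}
\tfrac12\|u(t)\|_H^2+\int_s^t\|u\|_V^2\dd r\le\tfrac12\|u(s)\|_H^2
\end{equation}
for $s=0$ and a.e.\ $s$, and all $t\in[s,T]$. For $u\in\A$ and $\psi\in L^2V^*$, put
\[
M(u,\psi)(t)\coloneqq u(t)-u_0-\int_0^t\big[\Delta u+B(\psi-u,u)\big]\dd s\in H^{-3}.
\]
If $M(u,\psi)=0$, we call $u$ a \emph{Leray--Hopf solution to the skeleton equation} with control $\psi$.
\end{definition}

For $\psi=0$ these are the Leray--Hopf solutions to the Navier--Stokes equations. Write $L_j=B(\xi_j,\cdot)$. Sums over $j$ will always run over $\kappa_j\le n$.

\begin{definition}
A \emph{Leray--Hopf martingale solution} to \eqref{eq:SNS} consists of a filtered probability space, independent Brownian motions $\beta_j$, and an adapted process $Y$ with paths in $\A$ such that, in $H^{-3}$,
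\begin{equation}\label{eq:ito}
\dd Y=\Big[\Delta Y-B(Y,Y)+\frac\eps2\sum_jL_j^2Y\Big]\dd t+\sqrt\eps\sum_jL_jY\dd\beta_j .
\end{equation}
\end{definition}

Leray's regularization replaces $B(Y,Y)$ in \eqref{eq:ito} by $B(P_KY,Y)$. The resulting equation is coercive and has a unique solution $Y^{\eps,K}\in C([0,T];H)\cap L^2V$, see \cite[Th.\ 3.5]{AV}. Since each $L_j$ is skew-symmetric, this solution satisfies \eqref{eq:EI} pathwise. We call a Leray--Hopf martingale solution a \emph{Leray limit} if its law on $\X$ is a weak limit point of the laws of $Y^{\eps,K}$ as $K\to\infty$. Such solutions exist by the usual compactness method \cite{FlG}.

\subsection{Statement of the main result}
A family $(Y^\eps)$ satisfies the \emph{LDP} on $\X$ with rate function $I$ if $I$ has compact sublevel sets and, for all open $G$ and closed $F$,
\[
\liminf_{\eps\downarrow0}\eps\log\P(Y^\eps\in G)\ge-\inf_GI,\qquad\limsup_{\eps\downarrow0}\eps\log\P(Y^\eps\in F)\le-\inf_FI .
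\]
The \emph{Freidlin--Wentzell functional} is
\[
\IFW(u)\coloneqq\inf\big\{\tfrac12\|\psi\|_{L^2U}^2:\ u\text{ is a Leray--Hopf solution with control }\psi\big\},\qquad\inf\varnothing\coloneqq\infty .
\]

Let $\D=L^2(0,T;V\cap L^\infty)$. For $b\in\D$ and $f\in L^2V^*$, the linear equation $\partial_tu=\Delta u+B(b,u)+f$ has a unique solution in $L^\infty H\cap L^2V$ for each initial value in $H$. It satisfies the energy equality, and so
\begin{equation}\label{eq:stab}
\|u\|_{L^\infty H}^2\le\|u(0)\|_H^2+\|f\|^2_{L^2V^*}.
\end{equation}
Note that this bound does not involve $b$. The solution $u_b$ with $f=0$ and initial value $u_0$ is called the \emph{Oseen flow} of $b$. It is a Leray--Hopf solution with control $b+u_b$. The \emph{relaxed rate function} is
\begin{equation}\label{eq:I}
I(u)\coloneqq\inf\Big\{\liminf_{l\to\infty}\tfrac12\|b_l+u_{b_l}\|^2_{L^2U}:\ b_l\in\D,\ u_{b_l}\to u\text{ in }\X\Big\}.
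\end{equation}

\begin{theorem}\label{th:main}
There is an absolute constant $\gamma\in(0,\frac12]$ with the following property. Let Assumption \ref{ass} hold, and let $(Y^\eps)$ be any family of Leray--Hopf martingale solutions to \eqref{eq:SNS}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\inf_rr^{\gamma}\vartheta(r)>0$ and $\eps n^{100}\to0$, then $(Y^\eps)$ satisfies the LDP on $\X$ with rate function $I$. Moreover, $I(u)=0$ if and only if $u$ is a Leray--Hopf solution to the Navier--Stokes equations.
\item If $\vartheta(r)\to0$ and $\inf_r\vartheta(r^2)/\vartheta(r)>0$, then the condition on $\vartheta$ in \textup{(i)} holds and $I=\IFW$.
\item If each $Y^\eps$ is a Leray limit, then the LDP with rate function $I$ holds under Assumption \ref{ass} alone.
\end{enumerate}
\end{theorem}

We have not optimized the exponents $\gamma$ and $100$.

\section{Approximation of solutions to the skeleton equation}

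This section is deterministic. Its purpose is the following result, which will give both the upper bound in Theorem \ref{th:main}(i) and the identification of $I$.

\begin{theorem}\label{th:approx}
There is an absolute constant $a\ge1$ with the following property. Suppose that $\inf_r r^{1/2}\vartheta(r)>0$. Let $n$ run through a sequence tending to infinity, let $u_n\in\A$, and let $(\psi_n)$ be bounded in $L^2U$. Assume that
\[
\sup_{t}\|M(u_n,\psi_n)(t)\|_{H^{-3}}\le n^{-44},\qquad\omega_n\coloneqq\frac1n+\|(1-P_n)\psi_n\|_{L^2V^*}=o\big(\vartheta(n^a)\big).
\]
Then there are smooth $b_n\in\D$ such that
\[
\|u_{b_n}-u_n\|_\X\to0,\qquad\|b_n+u_{b_n}\|_{L^2U}\le\|\psi_n\|_{L^2U}+o(1).
\]
\end{theorem}

We first explain how a stress $R$ acting on a smooth flow $v$ can be replaced by a drift $\dv\Phi$. For a correction $w$, put
\[
\mathcal E(v,R;w,\Phi)\coloneqq\partial_tw-\Pi\dv\big(\nabla w+\nabla(v+w)\Phi-R\big).
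\]
If $\partial_tv=\Delta v+B(b,v)+\Pi\dv R+f$, then by \eqref{eq:skew},
\begin{equation}\label{eq:replace}
\partial_t(v+w)=\Delta(v+w)+B(b+\dv\Phi,v+w)+f+\mathcal E(v,R;w,\Phi)-B(b,w).
\end{equation}
So we want $w$, $\Phi$ and $\mathcal E$ to be small.

In the next two subsections, $v$ is a smooth $V$-valued field, $R$ is a smooth matrix field, and $\delta>0$ is small in terms of $T$. Constants $C$ depend at most on $T$. Parameters are \emph{chosen in order} if each is comparable to a fixed, sufficiently high power of the previous one, starting from $\delta$. Cut-off functions are rescalings of fixed ones. Consequently, all derivatives that occur are bounded by fixed powers of $1/\delta$.

\subsection{Pointwise dissipative stresses}

\begin{lemma}\label{lem:wave}
Let $\nu$ be a unit vector. Let $y,m$ be smooth fields orthogonal to $\nu$, with spatial support in a ball of radius $1$, regarded as a subset of $\R^3$. Let $K\ge1$ bound the $C^3$-norms of $v,y,m$. For $\lambda\ge1$, put
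\[
c=\sqrt2\cos(\lambda\nu\cdot x),\qquad\Phi=c\,(m\otimes\nu-\nu\otimes m),\qquad w=\lambda^{-2}\curl(c\,y\times\nu).
\]
Then $|w|+|\partial_tw|+|\nabla w+c\,y\otimes\nu|\le CK/\lambda$, and at every time,
\[
\big\|\Pi\dv\big(\nabla w+\nabla(v+w)\Phi-y\otimes m-c\,(\pi_\nu\nabla v\,m-y)\otimes\nu\big)\big\|_{V^*}\le CK^2/\lambda .
\]
\end{lemma}
\begin{proof}
The first bound follows from $\nu\times(y\times\nu)=y$. Since $(y\otimes\nu)\Phi=-c\,y\otimes m$, the matrix in the second bound equals
\[
(c^2-1)\,y\otimes m+c\,\big[(\nu\cdot\nabla v\,m)\,\nu\otimes\nu-(\nabla v\,\nu)\otimes m\big]+O(K^2/\lambda).
\]
Both terms have the form $g(\lambda\nu\cdot x)A$, where $g$ is periodic with mean zero and $A\nu$ is parallel to $\nu$. Subtracting $(\nu\cdot A\nu)\mathrm{Id}$ from $A$ changes the divergence by a gradient, so we may assume $A\nu=0$. Then the divergence is $g(\lambda\nu\cdot x)\dv A$. One integration by parts bounds it by $CK^2/\lambda$ in $V^*$.
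\end{proof}

\begin{lemma}\label{lem:local}
There is an absolute $a_1$ such that the following holds. Let $\|v\|_{C^3}+\|R\|_{C^1}\le1/\delta$ and $1\le\sigma\le1/\delta$. Then there exist a Lipschitz map $w\colon[0,T]\to V$ and a smooth skew-symmetric $\Phi$ with
\begin{gather}
\|w\|_{L^\infty H}\le\delta,\qquad\|\nabla\Phi\|_{L^\infty}\le\delta^{-a_1},\qquad\|\Phi\|_{L^2}^2\le C\sigma^{-1}\|R\|_{L^1}+\delta,\label{eq:loc1}\\
\|\mathcal E(v,R;w,\Phi)\|^2_{L^2V^*}\le C\sigma\|R\|_{L^1}+C\|(R:\nabla v)^-\|_{L^1}+\delta.\label{eq:loc2}
\end{gather}
\end{lemma}
\begin{proof}
Choose $h,\tau,\varrho,1/\lambda_1,1/\lambda_2$ in order, with $T/\tau$ an integer. Take a partition of unity $\sum_i\chi_i^2=1$ on $\T^3$ with $O(h^{-3})$ members, where $\chi_i\geq0$ is supported within distance $h$ of a point $x_i$. Split $[0,T]$ into periods $[t_l,t_l+\tau]$. On such a period put $\bar R=\sum_i\chi_i^2R(t_l,x_i)$.

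\emph{Step 1: algebra.} Fix $l,i$ and write $E=\nabla v(t_l,x_i)$ and $R^0=R(t_l,x_i)$. A traceless quadratic form vanishes on the vectors of some orthonormal basis. Hence there is an orthonormal basis $(f_k)_{k=1}^3$ with $R^0f_k\cdot Ef_k=\frac13R^0:E$ for all $k$. For each $k$ with $r\coloneqq R^0f_k\ne0$, put
\[
y=\big(\sigma|r|+(R^0:E)^-\big)^{1/2}\frac r{|r|},\qquad m=\frac{|r|}{|y|}f_k .
\]
The matrices $y\otimes m$ sum to $R^0$, and
\begin{equation}\label{eq:ym}
|m|^2\le|r|/\sigma\le|y|^2,\qquad y\cdot Em\ge-|y|^2 .
\end{equation}
Take a unit vector $\nu\perp y,m$ and put $q=\pi_\nu Em+2y$. Then $q\perp\nu$ and $q\cdot y\ge|y|^2$. Take a unit vector $\nu'\perp\nu,q$ and put $\mu=|q|(q\cdot y)^{-1/2}$. As $y\perp\nu$, we obtain
\begin{equation}\label{eq:mu}
\mu^2\pi_{\nu'}y=q,\qquad\mu\le|E|+2\le C/\delta .
\end{equation}

\emph{Step 2: one pulse.} Divide each period into equal slots, one for each pair $(i,k)$. For the slot of $(l,i,k)$, let $\chi=\eta(t)\chi_i(x)$ with $\eta\ge0$ and $\int\eta^2\dd t=\tau$. Let $0\le\tilde\chi\le1$ be equal to $1$ on the support of $\chi$. We take $\tilde\chi$ supported within distance $2h$ of $x_i$, and in an interior subinterval of the slot of relative length $\varrho$. Apply Lemma \ref{lem:wave} twice, with $(v,\nu,y,m,\lambda)$ replaced by
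\[
(v,\ \nu,\ \chi y,\ \chi m,\ \lambda_1)\qquad\text{and}\qquad(v+w_1,\ \nu',\ -\mu\chi c_1\pi_{\nu'}y,\ \mu\tilde\chi\nu,\ \lambda_2).
\]
This gives $(c_1,\Phi_1,w_1)$ and $(c_2,\Phi_2,w_2)$. By \eqref{eq:skew}, the cross term $\dv(\nabla w_2\Phi_1)$ equals $\dv(w_2\otimes\dv\Phi_1)$, which is negligible by the choice of $\lambda_2$. Thus, up to an error $\delta^2$ in $V^*$,
\[
\Pi\dv\big(\nabla(w_1+w_2)+\nabla(v+w_1+w_2)(\Phi_1+\Phi_2)\big)=\Pi\dv(\chi^2y\otimes m+G),
\]
where, by \eqref{eq:mu},
\[
G=\chi c_1(\pi_\nu\nabla v\,m-y-q)\otimes\nu+\mu\tilde\chi c_2\,\pi_{\nu'}\big(\nabla(v+w_1)\nu+\chi c_1y\big)\otimes\nu'.
\]
The first bracket equals $\pi_\nu(\nabla v-E)m-3y$, and $|\nabla v-E|\le1$ on the support of $\chi$. In the second, $|\nabla w_1\nu+\chi c_1y|\le1$ by Lemma \ref{lem:wave}. Therefore
\begin{equation}\label{eq:G}
|G|\le C\chi|y|+C\delta^{-2}\tilde\chi,\qquad|\Phi_1+\Phi_2|\le C\chi|m|+C\delta^{-1}\tilde\chi .
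\end{equation}
Also, $w_1,w_2$ and their time derivatives are bounded by $\delta^2$.

\emph{Step 3: summation.} Sums now run over all pulses, which have disjoint time supports. Put
\[
w_*(t)=\Pi\dv\int_0^t\Big(\sum\chi^2y\otimes m-\bar R\Big)\dd s,\qquad w=w_*+\sum(w_1+w_2),\qquad\Phi=\sum(\Phi_1+\Phi_2).
\]
The integral vanishes at the end of each period. Hence $|w_*|+|\nabla w_*|\le C\tau\delta^{-1}h^{-3}\le\delta^2$.

By \eqref{eq:ym}, $\sum\iint\chi^2|m|^2$ is bounded by a Riemann sum of $3\sigma^{-1}|R|$. Similarly, $\sum\iint\chi^2|y|^2$ is bounded by a Riemann sum of $3\sigma|R|+3(R:\nabla v)^-$. These sums differ from the integrals by $O(h\delta^{-2})$. Furthermore, $\sum\iint\tilde\chi^2\le\varrho T$. With \eqref{eq:G} this proves \eqref{eq:loc1}. Finally, up to $O(\delta^2)$ in $L^\infty V^*$,
\[
\mathcal E(v,R;w,\Phi)=\Pi\dv\Big(R-\bar R-\sum G-\nabla w_*(\mathrm{Id}+\Phi)\Big).
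\]
Since $|R-\bar R|\le Ch/\delta$ and $\|\Phi\|^2_{L^2}\le C/\delta$, the same estimates give \eqref{eq:loc2}.
\end{proof}

\subsection{Stresses that are dissipative on average}
The energy inequality only gives information on the total work
\[
\W(t)\coloneqq\int_{\T^3}R:\nabla v\dd x .
\]
We now spread this work evenly in space. The point is that the $L^1$-norm of the stress grows only by a constant factor, however large $R:\nabla v$ may be.

\begin{lemma}\label{lem:gauge}
There is an absolute $a_2\geq 2$ such that the following holds. If $\|v\|_{C^{10}}+\|R\|_{C^{10}}\le1/\delta$, then there are smooth $w_0$, with values in $V$, and $R_1$ such that $\|v+w_0\|_{C^3}+\|R_1\|_{C^1}\le\delta^{-a_2}$ and
\begin{gather}
\|w_0\|_{L^\infty H}+\|\partial_tw_0-\Delta w_0+\Pi\dv(R-R_1)\|_{L^2V^*}\le\delta^2,\label{eq:g1}\\
\|R_1\|_{L^1}\le C\|R\|_{L^1}+\delta^2,\qquad\|(R_1:\nabla(v+w_0))^-\|_{L^1}\le\|\W^-\|_{L^1(0,T)}+\delta^2.\label{eq:g2}
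\end{gather}
\end{lemma}
\begin{proof}
Choose $\tau,\varrho,1/\ell,1/\lambda$ in order, with $T/\tau$, $\ell$ and $\lambda$ integers.

\emph{Step 1: a concentrated energy current.} Put $\phi=R:\nabla v-\W$ and $J^0=\nabla\Delta^{-1}\phi$. Let $\chi\ge0$ be smooth on the circle, with mean one and support of measure at most $\varrho$. With indices modulo $3$, define
\[
J^1_i=J^0_i\,\chi(\ell x_{i+1}),\qquad J=J^1+\nabla\Delta^{-1}(\phi-\dv J^1),\qquad W=(|J|^2+\varrho)^{1/6}.
\]
Then $\dv J=\phi$. Since $\phi-\dv J^1=\sum_i\partial_iJ^0_i\,(1-\chi(\ell x_{i+1}))$, an integration by parts gives $\|(J-J^1)(t)\|_{L^2}\le C\delta^{-2}/\ell$. By H\"older's inequality, $\int|J^1|^{2/3}\dd x\le C\delta^{-2}\varrho^{1/3}$. As $|J|\le W^3$, at every time
\begin{equation}\label{eq:W}
\int\frac{|J|}W\dd x\le\int W^2\dd x\le\tau^2 .
\end{equation}

\emph{Step 2: an auxiliary flow.} The field
\[
z_0(x)=(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1)
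\]
satisfies $\curl z_0=z_0$. Each $\partial_iz_0$ is a unit vector with vanishing $i$th component, so the three cannot all be parallel. Thus $\nabla z_0$ has rank at least two everywhere.

Let $0\le\eta\le1$ be a $\tau$-periodic function with $|\eta'|\le C\lambda^2$. In each period it is supported in an interval of length $3\lambda^{-2}$, and equals $1$ on the middle third. Let $\theta\ge0$ be $\tau$-periodic with mean one, and supported inside these middle thirds. Put $\Theta(t)=\int_0^t(\theta-1)\dd s$, so that $|\Theta|\le\tau$. Define
\[
w_*=\Theta\,\Pi\dv R,\qquad z=\eta\lambda^{-1}\curl\big(Wz_0(\lambda x)\big),\qquad w_0=w_*+z,\qquad E=\nabla(v+w_0).
\]
Recall that $W\ge\varrho^{1/6}$ and that $\lambda$ is chosen last. Hence $|z|\le CW$, $|\nabla z|\le C\lambda W$ and $|\nabla E|\le C\lambda^2W$. Moreover, where $\eta=1$, the matrix $E/(\lambda W)$ is close to $(\nabla z_0)(\lambda x)$. There it lies in a fixed compact set of matrices of rank at least two.

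\emph{Step 3: a divergence-free stress.} Where $\eta=1$, the matrix $\Gamma=(E:E)\mathrm{Id}-E^\top E$ is therefore invertible. Let $E_i$ be the rows of $E$, which are gradients. Let $S$ be the matrix with rows $\curl A_i$, where
\[
A_i=-E_i\times\Gamma^{-1}\mathcal J,\qquad\mathcal J=J+R^\top z .
\]
Then $\dv S=0$. Since $\sum_i(E_i\times\zeta)\times E_i=\Gamma\zeta$ for every vector $\zeta$, we have $S:E=\dv\sum_iA_i\times E_i=-\dv\mathcal J$. Consequently,
\begin{equation}\label{eq:work}
(R+S):E=\W+R:\nabla w_*-z\cdot\dv R .
\end{equation}
The field $A_i$ is linear in $\mathcal J$ and homogeneous of degree $-1$ in $E$. So Step 2 yields
\begin{equation}\label{eq:S}
|S|\le C\frac{|\mathcal J|}W+C\frac{|\nabla\mathcal J|}{\lambda W}\le C\frac{|J|}W+C|R|+\tau .
\end{equation}

Put $R_1=\theta(R+S)$. For Lipschitz $g$ we have $|\int_0^T(\theta-1)g\dd t|\le\tau T\operatorname{Lip}(g)$. Apply this to $\|R(t)\|_{L^1}$ and to $\W^-$. Then \eqref{eq:W}, \eqref{eq:work} and \eqref{eq:S} give \eqref{eq:g2}. Next,
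\[
\partial_tw_0-\Delta w_0+\Pi\dv(R-R_1)=\Theta\,(\partial_t-\Delta)\Pi\dv R+(\partial_t-\Delta)z .
\]
The first term on the right is $O(\tau/\delta)$. The second has $V^*$-norm at most $C\lambda\|W(t)\|_{L^2}\le C\lambda\tau$. It vanishes outside a set of times of measure $3T\lambda^{-2}/\tau$. Its norm in $L^2V^*$ is thus at most $C\sqrt\tau$. Also $\|w_0\|_{L^\infty H}\le C\tau/\delta$, and \eqref{eq:g1} follows.
\end{proof}

\begin{proposition}\label{prop:real}
There is an absolute $a_3$ such that the following holds. Let $\|v\|_{C^{10}}+\|R\|_{C^{10}}\le1/\delta$ and $1\le\sigma\le1/\delta$. Then there exist a Lipschitz map $w\colon[0,T]\to V$ and a smooth skew-symmetric $\Phi$ with
\begin{gather*}
\|w\|_{L^\infty H}\le\delta,\qquad\|\nabla\Phi\|_{L^\infty}\le\delta^{-a_3},\qquad\|\Phi\|_{L^2}^2\le C\big(\sigma^{-1}\|R\|_{L^1}+\delta\big),\\
\|\mathcal E(v,R;w,\Phi)\|^2_{L^2V^*}\le C\big(\sigma\|R\|_{L^1}+\|\W^-\|_{L^1(0,T)}+\delta\big).
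\end{gather*}
\end{proposition}
\begin{proof}
Take $w_0,R_1$ from Lemma \ref{lem:gauge}. Apply Lemma \ref{lem:local} to $(v+w_0,R_1)$, with $\delta^{a_2}$ in place of $\delta$, to obtain $(w',\Phi)$. Put $w=w_0+w'$ and use
\[
\mathcal E(v,R;w,\Phi)=\mathcal E(v+w_0,R_1;w',\Phi)+\partial_tw_0-\Delta w_0+\Pi\dv(R-R_1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:approx}}
We drop the index $n$ from $u$ and $\psi$, and write
\[
M=M(u,\psi),\qquad b=\psi-u,\qquad b_0=P_nb,\qquad g=1+\|u\|_V^2+\|b\|_{V^*}^2 .
\]
Constants are independent of $n$, which is taken large. We have $\int_0^Tg\dd t\le C$ and $\|b-b_0\|_{L^2V^*}\le C\omega_n$.

\emph{Step 1: filtering.} Let $\chi(k)$ be $e^{-|k|^4}$ times a smooth radial cut-off that equals $1$ for $|k|\le1$ and $0$ for $|k|\ge2$. Then $1-\chi(k)^2$ is comparable to $\min(1,|k|^4)$. Let $S_N$ be the Fourier multiplier $\chi(k/N)$ and put
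\[
e_*(t)=\tfrac12\|u(t)\|_H^2-\tfrac12\|S_Nu(t)\|_H^2 .
\]
The sum of $N^2\min(1,|k|^4/N^4)$ over dyadic $N$ is at most $C|k|^2$. So we can fix a dyadic $N\in[n^3,n^4]$ for which the first inequality below holds:
\begin{equation}\label{eq:tail}
N^2\int_0^Te_*\dd t\le\frac C{\log n},\qquad\|\nabla S_Nu(t)\|_{L^\infty}\le CN^{5/2}e_*(t)^{1/2}.
\end{equation}
The second follows from the Cauchy--Schwarz inequality and $\sum_{0<|k|\le2N}N^4|k|^{-2}\le CN^5$.

The field $v_0=S_N(u-M)$ is absolutely continuous in time and solves
\begin{gather*}
\partial_tv_0=\Delta S_Nu+B(b_0,S_Nu)+\Pi\dv R_0,\\
R_0=S_N\big(\nabla u\,\mathcal K(b-b_0)\big)+\big[S_N(u\otimes b_0)-S_Nu\otimes b_0\big].
\end{gather*}
The operator $S_N$ is convolution with a Schwartz kernel at scale $1/N$. Hence the commutator has $L^1(\T^3)$-norm at most $CN^{-1}\|u\|_H\|b_0\|_V\le Cn^{-1}\|b\|_{V^*}$. It follows that $\|R_0\|_{L^1}\le C\omega_n$.

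\emph{Step 2: the stored energy.} Put $\W_0=\int R_0:\nabla v_0\dd x$. Testing the equation with $v_0$ gives, for $s\le t$,
\[
\tfrac12\|S_Nu(t)\|_H^2-\tfrac12\|S_Nu(s)\|_H^2=-\int_s^t\big(\W_0+\|S_Nu\|_V^2\big)\dd r+O(N^6n^{-44}),
\]
where the error collects all terms containing $M$. It is at most $N^{-4}$. Comparing with \eqref{eq:EI}, we see that $D(t)=\int_0^t\W_0\dd r-e_*(t)$ is bounded by $C$ and satisfies
\[
D(t)\ge D(s)-N^{-4}\qquad\text{for $s=0$ and a.e.\ $s$, and all $t\ge s$}.
\]
Let $D^\flat(s)=\inf_{t\ge s}D(t)$, extended by $D^\flat(0)$ to $s<0$. This function is non-decreasing, $D^\flat\le D$ everywhere, and $D^\flat\ge D-N^{-4}$ at $0$ and almost everywhere. Define
\[
e(t)=\int_0^t\W_0\dd r-N^3\int_{t-N^{-3}}^tD^\flat\dd r+N^{-4}.
\]
Then
\begin{equation}\label{eq:e}
e\ge e_*+N^{-4},\qquad0\le\W_0-\dot e\le CN^3,\qquad\int_0^T(e-e_*)\dd t\le CN^{-3}.
\end{equation}
Moreover, $e(0)\le e_*(0)+2N^{-4}\to0$. Put $\alpha=\sqrt{2e}$. By \eqref{eq:tail} and \eqref{eq:e}, we have $N\|\alpha\|_{L^2(0,T)}\to0$ and $\|\nabla v_0(t)\|_{L^\infty}\le CN^{5/2}\alpha(t)$. Hence $\dot\alpha\le\W_0/\alpha\le CN^{5/2}\|R_0(t)\|_{L^1}$. Since $\alpha\ge0$, this one-sided bound gives
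\begin{equation}\label{eq:alpha}
\int_0^T|\dot\alpha|\dd t\le\alpha(0)+CN^{5/2}\omega_n .
\end{equation}

\emph{Step 3: the reservoir.} Fix a skew-symmetric Schwartz field $Z_0$ on $\R^3$ with Fourier support in $\{4\le|k|\le8\}$ and $\dv Z_0\ne0$. Let $Z$ be the periodization of $Z_0(Nx)$, normalized so that $\varphi=\dv Z$ has $\|\varphi\|_H=1$. By scaling, $\|Z\|_{L^1(\T^3)}\le CN^{-5/2}$. Put
\[
v=v_0+\alpha\varphi,\qquad R=R_0+\dot\alpha Z-\alpha\,\varphi\otimes b_0,\qquad f=-\alpha\Delta\varphi+\Delta S_NM+B(b_0,S_NM).
\]
Then $\partial_tv=\Delta v+B(b_0,v)+\Pi\dv R+f$. From \eqref{eq:tail}, \eqref{eq:alpha} and $\|b_0\|_\X\le Cn$, we obtain
\begin{equation}\label{eq:sub}
\|R\|_{L^1}\le C\omega_n,\qquad\|f\|_{L^2V^*}+\|v-u\|_\X+\|v(0)-u_0\|_H\to0 .
\end{equation}
The fields $v_0$, $R_0$ and $b_0\cdot\nabla v_0$ have frequencies at most $3N$, whereas $Z$ has frequencies at least $4N$. Also $\int\varphi\cdot(b_0\cdot\nabla\varphi)\dd x=0$. So all cross terms in the total work vanish, and
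\begin{equation}\label{eq:pos}
\W=\int R:\nabla v\dd x=\W_0-\alpha\dot\alpha=\W_0-\dot e\ge0 .
\end{equation}

\emph{Step 4: smoothing in time.} By Bernstein's inequality and \eqref{eq:e}, there is an absolute $p$ such that, with norms on $\T^3$,
\[
\|v(t)\|_{C^{10}}\le n^p,\qquad\|\partial_tv(t)\|_{C^{10}}+\|R(t)\|_{C^{10}}\le n^pg(t),\qquad\|b_0(t)\|_{L^\infty}\le n^3g(t)^{1/2}.
\]
As $g$ is only integrable, we change time before mollifying. For small $\tau>0$, let $\phi$ be the inverse of $s\mapsto s+\tau\int_0^sg\dd r$. Its domain contains $[0,T+\tau^2]$, and
\[
0<\phi'\le1,\qquad\phi'\cdot(g\circ\phi)\le1/\tau,\qquad0\le t-\phi(t)\le C\tau .
\]
Let $[\,\cdot\,]$ denote averaging over $[t,t+\tau^2]$ against a smooth probability density. Put $\mathcal Th=[\phi'\cdot(h\circ\phi)]$. Then $\mathcal T$ is a positive contraction on $L^1$ and $L^2$ in time. Set
\[
\bar v=[v\circ\phi],\qquad\bar R=\mathcal TR,\qquad\bar b=\mathcal Tb_0 ,
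\]
so that $\partial_t\bar v=\mathcal T\partial_tv$.

The map $v\circ\phi$ is Lipschitz in $C^{10}(\T^3)$ with constant $n^p/\tau$. On $[t,t+\tau^2]$ it thus differs from $\bar v(t)$ by at most $n^p\tau$. Therefore
\[
\|\mathcal TB(b_0,v)-B(\bar b,\bar v)\|_{L^2V^*}+\Big\|\int\bar R:\nabla\bar v\dd x-\mathcal T\W\Big\|_{L^1(0,T)}\le Cn^{2p+3}\tau .
\]
We also have $\int(1-\phi')\dd t\le C\tau$, and $v$ has variation at most $Cn^p$. Hence
\[
\|\mathcal Tv-\bar v\|_{L^2V}+\|\bar v-v\|_\X\le Cn^p\sqrt\tau .
\]
Take $\tau=n^{-2p-4}$. Then $\partial_t\bar v=\Delta\bar v+B(\bar b,\bar v)+\Pi\dv\bar R+\bar f$, where $(\bar v,\bar R,\bar f)$ again satisfies \eqref{eq:sub}. By \eqref{eq:pos}, the negative part of the total work tends to zero in $L^1(0,T)$. Furthermore, $\bar v,\bar R,\bar b$ are smooth, and $\|\bar v\|_{C^{10}}+\|\bar R\|_{C^{10}}\le n^{q}$ for an absolute $q\ge4$.

\emph{Step 5: conclusion.} Put $a=2qa_3+2$, $\delta=n^{-q}$ and $\sigma=\vartheta(1)/\vartheta(n^a)$. By hypothesis $\sigma\omega_n\to0$, and in particular $1\le\sigma\le n$. Let $(w,\Phi)$ be given by Proposition \ref{prop:real} for $(\bar v,\bar R)$, and put $b_n=\bar b+\dv\Phi$. Then $\mathcal E\to0$ in $L^2V^*$, and $\|B(\bar b,w)\|_{L^2V^*}\le Cn^3\delta\to0$. By \eqref{eq:replace} and \eqref{eq:stab}, $u_{b_n}-\bar v-w\to0$ in $L^\infty H$. Thus $\|u_{b_n}-u\|_\X\to0$.

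It remains to estimate the control
\[
b_n+u_{b_n}=\mathcal TP_n\psi+(u_{b_n}-\mathcal TP_nu)+\dv\Phi .
\]
The first term has norm at most $\|\psi\|_{L^2U}$. The second tends to zero in $\X\hookrightarrow L^2U$, because $u_{b_n}-\mathcal Tv$ and $v-P_nu$ do. For the third, split at frequency $n^a$:
\[
\|\dv\Phi\|_{L^2U}^2\le C\sigma^2\|\Phi\|_{L^2}^2+Cn^{-a}\|\nabla\Phi\|_{L^2}^2\le C\big(\sigma\omega_n+\sigma^2\delta+n^{-2}\big)\to0 .
\]
This proves the theorem.\qed

\section{Proof of the large deviation principle}

Throughout this section Assumption \ref{ass} holds. We put $\gamma=1/(2a)$, with $a$ from Theorem \ref{th:approx}.

\subsection{The rate function}

\begin{lemma}\label{lem:cpt}
Let $u_l\in\A$, and let $(\psi_l)$ be bounded in $L^2U$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M(u_l,\psi_l)\to0$ uniformly in $H^{-3}$, then $(u_l)$ is relatively compact in $\X$.
\item Suppose that $M(u_l,\psi_l)=0$, $u_l\to u$ in $\X$ and $\psi_l\to\psi$ weakly in $L^2U$. Suppose also that $\sup_l\|(1-P_K)\psi_l\|_{L^2V^*}\to0$ as $K\to\infty$. Then $u$ is a Leray--Hopf solution with control $\psi$.
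\end{enumerate}
\end{lemma}
\begin{proof}
(i): By \eqref{eq:B} and \eqref{eq:EI}, $u_l-M(u_l,\psi_l)$ is bounded in $W^{1,1}(0,T;H^{-3})$. So each Fourier coefficient of $u_l$ is relatively compact in $L^2(0,T)$. The bound in $L^2V$ makes the high modes uniformly small.

(ii): By \eqref{eq:B}, $B((1-P_K)\psi_l,u_l)$ is uniformly small in $L^1H^{-3}$ for large $K$. In $B(P_K\psi_l-u_l,u_l)$, the first argument converges weakly in $\X$ and the second strongly. We can thus pass to the limit in the integral equation. This gives a weakly continuous version of $u$ such that $u_l(t)\to u(t)$ weakly for all $t$. Along a subsequence, $u_l(s)\to u(s)$ strongly for a.e.\ $s$. Now \eqref{eq:EI} follows by lower semicontinuity.
\end{proof}

\begin{proposition}\label{prop:rate}
The function $I$ has compact sublevel sets. If $\inf_r r^\gamma\vartheta(r)>0$, its zeros are the Leray--Hopf solutions to the Navier--Stokes equations. Moreover, Theorem \ref{th:main}\textup{(ii)} holds.
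\end{proposition}
\begin{proof}
By its definition, $I$ is lower semicontinuous. Lemma \ref{lem:cpt}(i) then gives compactness. If $I(u)=0$, Lemma \ref{lem:cpt}(ii) applies with $\psi_l\to0$ strongly. The converse is Theorem \ref{th:approx} with $u_n=u$ and $\psi_n=0$, since $\vartheta(n^a)\ge cn^{-1/2}$.

Now let $\vartheta$ be as in Theorem \ref{th:main}(ii). We have
\[
\|(1-P_K)\psi\|_{L^2V^*}\le\vartheta(K)\|(1-P_K)\psi\|_{L^2U}.
\]
As $\vartheta(K)\to0$, Lemma \ref{lem:cpt}(ii) shows that $\IFW\le I$. Iterating $\vartheta(r^2)\ge c\vartheta(r)$ gives $\vartheta(n^a)\ge c'\vartheta(n)$, and also a lower bound for $\vartheta$ by a negative power of $\log(1+r)$. Hence $\omega_n=o(\vartheta(n^a))$ for every fixed $\psi\in L^2U$. Theorem \ref{th:approx} with $u_n=u$ and $\psi_n=\psi$ yields $I\le\IFW$.
\end{proof}

\subsection{The lower bound}
Let $Y=Y^\eps$ be a Leray--Hopf martingale solution. Suppose that $\Q\ll\P$, and that $\tilde\beta_j=\beta_j-\eps^{-1/2}\int_0^\cdot h_j\dd s$ are independent Brownian motions under $\Q$. Put $\psi=\sum_jh_j\xi_j$, so that $\|\psi\|_U=|h|$. By \eqref{eq:ito}, $\Q$-a.s.,
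\[
M(Y,\psi)(t)=\sqrt\eps\sum_j\int_0^tL_jY\dd\tilde\beta_j+\frac\eps2\sum_j\int_0^tL_j^2Y\dd s .
\]
We have $\sum_j\|\xi_j\|_{L^\infty}^2\le Cn^5$ and $\|L_j^2Y\|_{V^*}\le\|\xi_j\|^2_{L^\infty}\|Y\|_V$. So \eqref{eq:EI} and Doob's inequality give
\begin{equation}\label{eq:M}
\E_\Q\sup_t\|M(Y,\psi)(t)\|_{H^{-3}}^2\le C\eps n^5 .
\end{equation}

\begin{proposition}\label{prop:lower}
Every family of Leray--Hopf martingale solutions satisfies the lower bound with rate function $I$.
\end{proposition}
\begin{proof}
Let $G$ be open. By \eqref{eq:I}, it suffices to obtain the bound $-\frac12\|b+u_b\|^2_{L^2U}$ for each $b\in\D$ with $u_b\in G$. We use the feedback control $\psi^\eps=P_n(b+Y^\eps)$. It is adapted, and by \eqref{eq:EI} its norm in $L^2U$ is bounded by a constant. Girsanov's theorem gives a measure $\Q^\eps$ as above, with relative entropy
\[
\mathsf H(\Q^\eps|\P)=\frac1{2\eps}\E_{\Q^\eps}\|\psi^\eps\|^2_{L^2U}.
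\]

We claim that $Y^\eps\to u_b$ in $\X$, in $\Q^\eps$-probability. Indeed, let $n_l\to\infty$, $u_l\in\A$ and $\psi_l=P_{n_l}(b+u_l)$, and suppose that $M(u_l,\psi_l)\to0$ uniformly. Then $\psi_l-u_l\to b$ in $\X$. By Lemma \ref{lem:cpt}(i), $(u_l)$ is relatively compact. Every limit point lies in $L^\infty H\cap L^2V$ and solves the linear equation with drift $b$, so it equals $u_b$. The claim now follows from \eqref{eq:M}.

Thus $\Q^\eps(Y^\eps\in G)\to1$. By \eqref{eq:ehrling}, also $\eps\mathsf H(\Q^\eps|\P)\to\frac12\|b+u_b\|^2_{L^2U}$. Lemma \ref{lem:entropy}(ii) finishes the proof.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Under the hypotheses of Theorem \ref{th:main}\textup{(i)} or \textup{(iii)}, the upper bound holds with rate function $I$.
\end{proposition}
\begin{proof}
Suppose not. Then there are a closed set $F$ and numbers $0<c<c'<\inf_FI$ such that $\P(Y^\eps\in F)\ge2e^{-c/\eps}$ along a sequence $\eps\downarrow0$. We will find $b_\eps\in\D$ with
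\begin{equation}\label{eq:goal}
\operatorname{dist}_\X(u_{b_\eps},F)\to0,\qquad\limsup_\eps\tfrac12\|b_\eps+u_{b_\eps}\|^2_{L^2U}\le c'.
\end{equation}
By Lemma \ref{lem:cpt}(i), this produces a point of $F$ at which $I\le c'$, a contradiction.

\emph{Case (i).} Let $\Q^\eps=\P(\,\cdot\,|\,Y^\eps\in F)$, so that $\eps\mathsf H(\Q^\eps|\P)\le c$. Lemma \ref{lem:entropy}(i) gives a control $\psi^\eps=P_n\psi^\eps$ with $\frac12\E_{\Q^\eps}\|\psi^\eps\|^2_{L^2U}\le c$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\Q^\eps\big(\tfrac12\|\psi^\eps\|^2_{L^2U}\le c'\big)\ge1-c/c'>0 .
\end{equation}
By \eqref{eq:M}, the bound $\sup_t\|M(Y^\eps,\psi^\eps)\|_{H^{-3}}\le n^{-44}$ fails with probability at most $C\eps n^{93}\to0$. For small $\eps$ we can therefore pick one realization with $Y^\eps\in F\cap\A$ that satisfies both bounds. For it, $\omega_n=1/n=o(\vartheta(n^a))$. Theorem \ref{th:approx} gives \eqref{eq:goal}.

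\emph{Case (iii).} Let $F_\eps$ be the open $\eps$-neighbourhood of $F$. By the portmanteau theorem, there is $K\ge1/\eps$ such that $Y=Y^{\eps,K}$ satisfies $\P(Y\in F_\eps)\ge e^{-c/\eps}$. Conditioning on this event gives $\Q^\eps$ and $\psi^\eps$ with \eqref{eq:markov}. The drift $b=\psi^\eps-P_KY$ is adapted and belongs to $\D$ a.s. So $u_b$ is adapted, and $X=Y-u_b$ solves
\[
\dd X=\Big[\Delta X+B(b,X)+\frac\eps2\sum_jL_j^2Y\Big]\dd t+\sqrt\eps\sum_jL_jY\dd\tilde\beta_j,\qquad X(0)=0 .
\]
It\^o's formula, skew-symmetry and \eqref{eq:EI} yield
\[
\E_{\Q^\eps}\|X(t)\|_H^2\le\eps\sum_j\E_{\Q^\eps}\int_0^t(L_jY,L_ju_b)_H\dd s\le C\eps n^5\to0 .
\]
Pick realizations with $Y\in F_\eps$, $\frac12\|\psi^\eps\|^2_{L^2U}\le c'$ and $\|X\|_\X\to0$. For these, $b+u_b-\psi^\eps=u_b-P_KY$ is bounded in $L^2V$ and tends to zero in $\X$. Now \eqref{eq:ehrling} gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
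Proposition \ref{prop:rate} gives the compactness of the sublevel sets, the description of the zeros, and part (ii). The two bounds in parts (i) and (iii) are Propositions \ref{prop:lower} and \ref{prop:upper}.\qed

\section{Application to deterministic Leray--Hopf solutions}

Leray obtained weak solutions as limits of Oseen flows. Every Leray--Hopf solution is such a limit, if the drift is only required to converge in a weak norm.

\begin{corollary}
A path $u\in\X$ is a Leray--Hopf solution to the Navier--Stokes equations if and only if there are smooth $b_l\in\D$ with $u_{b_l}\to u$ in $\X$ and $b_l\to-u$ in $L^2H^{-1+\gamma}$.
\end{corollary}
\begin{proof}
Take $\vartheta(r)=r^{-\gamma}$. Apply Theorem \ref{th:approx} with $\psi_n=0$, and Lemma \ref{lem:cpt}(ii).
\end{proof}

In the well-posed setting of \cite{TV}, the rate function has a single zero. Here the noise selects the class of Leray--Hopf solutions, but at the exponential scale it does not distinguish between them.

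\begin{corollary}
Under the hypotheses of Theorem \ref{th:main}\textup{(i)}, let $\mathcal S$ be the set of Leray--Hopf solutions to the Navier--Stokes equations with initial value $u_0$. For all $\rho>0$ and $u\in\mathcal S$,
\[
\lim_{\eps\downarrow0}\eps\log\P(\|Y^\eps-u\|_\X<\rho)=0,\qquad\limsup_{\eps\downarrow0}\eps\log\P(\operatorname{dist}_\X(Y^\eps,\mathcal S)\ge\rho)<0 .
\]
\end{corollary}
\begin{proof}
Use the LDP, the identity $\mathcal S=\{I=0\}$, and the compactness of the sublevel sets.
\end{proof}

\appendix
\section{}

We record two standard facts on relative entropy. The first goes back to F\"ollmer, and its proof follows \cite{Le}. It does not require the filtration to be Brownian.

\begin{lemma}\label{lem:entropy}
Let $\beta$ be a finite-dimensional Brownian motion on a filtered probability space. Let $\Q\ll\P$ have finite relative entropy $\mathsf H=\mathsf H(\Q|\P)$.
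\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a predictable $h$ with $\frac12\E_\Q\int_0^T|h|^2\dd t\le\mathsf H$ such that $\beta-\int_0^\cdot h\dd s$ is a Brownian motion under $\Q$.
\item If $\Q(G)>0$, then $\log\P(G)\ge-(\mathsf H+\log2)/\Q(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the inequality $\E_\Q X\le\mathsf H+\log\E_\P e^X$. It implies that $\beta(t)$ is $\Q$-integrable. For a bounded elementary process $k$, take $X=\int k\dd\beta-\frac12\int|k|^2\dd t$ and optimize over multiples of $k$. This gives
\[
\E_\Q\int_0^Tk\dd\beta\le\sqrt{2\mathsf H}\,\|k\|_{L^2(\mathrm{d}t\otimes\Q)}.
\]
The Riesz representation theorem yields $h$ with the stated bound such that $\beta-\int_0^\cdot h\dd s$ is a $\Q$-martingale. L\'evy's characterization gives (i). For (ii), take $X=-\mathbf 1_G\log\P(G)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} A.~Agresti and E.~Theewis, \emph{The large deviation principle for the stochastic 3D primitive equations with transport noise}, arXiv:2512.19541.

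\bibitem{AV} A.~Agresti and M.~Veraar, \emph{The critical variational setting for stochastic evolution equations}, Probab. Theory Related Fields 188 (2024).

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).

\bibitem{BD} A.~Budhiraja and P.~Dupuis, \emph{A variational representation for positive functionals of infinite dimensional Brownian motion}, Probab. Math. Statist. 20 (2000).

\bibitem{CS} M.~Camar-Eddine and P.~Seppecher, \emph{Determination of the closure of the set of elasticity functionals}, Arch. Ration. Mech. Anal. 170 (2003).

\bibitem{CL} A.~Cheskidov and X.~Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).

\bibitem{CM} I.~Chueshov and A.~Millet, \emph{Stochastic 2D hydrodynamical type systems: well posedness and large deviations}, Appl. Math. Optim. 61 (2010).

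\bibitem{FP} A.~Fannjiang and G.~Papanicolaou, \emph{Convection enhanced diffusion for periodic flows}, SIAM J. Appl. Math. 54 (1994).

\bibitem{FeG} B.~Fehrman and B.~Gess, \emph{Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift}, Invent. Math. 234 (2023).

\bibitem{FlG} F.~Flandoli and D.~Gatarek, \emph{Martingale and stationary solutions for stochastic Navier--Stokes equations}, Probab. Theory Related Fields 102 (1995).

\bibitem{GL} L.~Galeati and D.~Luo, \emph{LDP and CLT for SPDEs with transport noise}, Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024).

\bibitem{GHW} B.~Gess, D.~Heydecker and Z.~Wu, \emph{Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality}, arXiv:2311.02223.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.

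\bibitem{HWY} T.~Y.~Hou, Y.~Wang and C.~Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}, preprint (2025).

\bibitem{Le} C.~L\'eonard, \emph{Girsanov theory under a finite entropy condition}, S\'eminaire de Probabilit\'es XLIV, Springer, 2012.

\bibitem{MS} S.~Modena and L.~Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018).

\bibitem{QY} J.~Quastel and H.-T.~Yau, \emph{Lattice gases, large deviations, and the incompressible Navier--Stokes equations}, Ann. of Math. 148 (1998).

\bibitem{RZZ} M.~R\"ockner, T.~Zhang and X.~Zhang, \emph{Large deviations for stochastic tamed 3D Navier--Stokes equations}, Appl. Math. Optim. 61 (2010).

\bibitem{SS} S.~S.~Sritharan and P.~Sundar, \emph{Large deviations for the two-dimensional Navier--Stokes equations with multiplicative noise}, Stochastic Process. Appl. 116 (2006).

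\bibitem{Th} E.~Theewis, \emph{Large deviations for stochastic evolution equations beyond the coercive case}, arXiv:2512.19501.

\bibitem{TV} E.~Theewis and M.~Veraar, \emph{Large deviations for stochastic evolution equations in the critical variational setting}, arXiv:2402.16622.

\bibitem{Zh} V.~V.~Zhikov, \emph{Remarks on the uniqueness of a solution of the Dirichlet problem for second-order elliptic equations with lower-order terms}, Funct. Anal. Appl. 38 (2004).

\end{thebibliography}

\end{document}
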